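# The Hopf–Stiefel bound for isotropy over function fields of quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ and $q$ be anisotropic quadratic forms over an arbitrary field, and suppose that $q$ has isotropy index $i>0$ over the function field of $p$. We prove that
$$\dim q\ \ge\ i+i\circ(\dim p-\mathfrak i_1(p)),$$
where $\circ$ is the Hopf–Stiefel function, and that every value allowed by this inequality occurs. This proves, in all characteristics, Scully's conjectured generalization of Hoffmann's separation theorem. Karpenko's theorem on the first Witt index and the Karpenko–Merkurjev inequality are special cases. The proof uses neither of them, and it uses no Steenrod operations or motives. The same method proves Vishik's Main Tool Lemma over every field, and a numerical version of it whose range is up to twice as long.

## 1. Introduction

Let $F$ be any field, and let $p,q$ be anisotropic quadratic forms of dimension at least $2$ over $F$. In characteristic $2$ they may be degenerate. Let $P$ and $Q$ be their projective quadrics, and let $K=F(P)$. Write $\mathfrak i_0(\varphi)$ for the largest dimension of a totally isotropic subspace of a form $\varphi$, and set $\mathfrak i_1(p)=\mathfrak i_0(p_K)$. Put
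$$m=\dim p-\mathfrak i_1(p),\qquad n=\dim q,\qquad i=\mathfrak i_0(q_K),\qquad k=n-2i .$$
The integer $m$ is the *Izhboldin dimension* of $p$, normalized as in [S6]. Define $s$ by $2^s<\dim p\le 2^{s+1}$, and let $2^v$ be the largest power of $2$ dividing $m$.

We determine exactly which triples $(m,n,i)$ occur.

### Previous results

The following constraints are known.

1. **Separation.** If $i>0$, then $n>2^s$. This is due to Hoffmann [H1], and to Hoffmann–Laghribi [HL] in characteristic $2$.
2. **The Karpenko–Merkurjev inequality.** If $i>0$, then $n-i\ge m$. This is proved in [KM], and by Totaro [T] in characteristic $2$.
3. **The first Witt index.** One has $\mathfrak i_1(p)\le 2^v$. This is due to Karpenko [K1]. Characteristic $2$ was settled in three stages by Scully [S1], Primozic [Pr] and Karpenko [K3].
4. One has $i\le\max(n-m-2^v,\,2^v)$ in characteristic $\ne2$, and for quasilinear forms in characteristic $2$ (Scully [S2]).

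These say little when $q$ is much larger than $p$. Scully proposed the following constraint, which applies in all dimensions.

**Conjecture** ([S3], [S4, Conjecture 1.1]). *There is an integer $a\ge0$ with $|n-a2^{s+1}|\le k$.*

The conjecture has content when $k\le2^s-2$. In characteristic $\neq2$ it was known when $\dim p>2k-2^{s-1}$, in particular when $k\le 2^{s-1}+2^{s-2}$ [S5], and in some further special cases [S3]. For quasilinear forms it was proved in part in [S4] and in full in [S6]. The latter paper also finds the optimal refinement in terms of $m$ for quasilinear forms, and predicts that this refinement holds in general.

### New results

For positive integers $a,b$, the *Hopf–Stiefel number* $a\circ b$ is the least $r$ such that
$$(X+Y)^r=0\quad\text{in }\ \mathbb F_2[X,Y]/(X^a,Y^b).$$

**Theorem A.** *If $i>0$, then*
$$n\ \ge\ i+i\circ m. \tag{1}$$
*Conversely, let $m,n,i$ be positive integers satisfying (1). Then every field has a purely transcendental extension over which there are anisotropic forms $p,q$ with these invariants.*

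**Corollary B.** *Scully's conjecture holds for all anisotropic quadratic forms over all fields.*

Plagne [Pl] showed that $a\circ b=\min_{u\ge0}2^u(\lceil a/2^u\rceil+\lceil b/2^u\rceil-1)$. So (1) can be restated as follows:
$$\text{for some }u\ge 0,\text{ the interval }[i,\,n-i]\text{ contains at least }\lceil m/2^u\rceil\text{ multiples of }2^u. \tag{2}$$

Theorem A contains statements 1–4 above. For quasilinear forms it is essentially the result of [S6]. It is new for all other classes of forms, including forms in characteristic $0$. It proves the refinement predicted in [S6, Theorem 1.2(2)] whenever $m>2^s$. For $m=2^s$ that prediction has an additional clause about forms that are not Pfister neighbours. That clause depends on more than $(m,n,i)$, and we do not address it.

Theorem A also extends Pfister's theorem on products of sums of squares ([Pf]; see [Sh, Chapter 14]) to arbitrary anisotropic forms.

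**Corollary C.** *Let $\sigma,\tau,\rho$ be nonzero anisotropic forms over a field $F_0$, and let $X,Y$ be tuples of independent variables. If $\rho$ represents $\sigma(X)\tau(Y)$ over $F_0(X,Y)$, then $\dim\rho\ge\dim\sigma\circ\dim\tau$.*

The method applies to cycles on any smooth variety.

**Theorem D.** *Let $Y$ be a smooth $F$-variety and let $y\in \mathrm{CH}^c(Y_K)$. There is a class $y'\in\mathrm{CH}^c(Y)$ with the following two properties.*

* **(a)** *Suppose that $Y$ is complete and that $L/K$ is a field extension with $c\le\dim p-\mathfrak i_0(p_L)-2$. Then*
$$\deg(y_L\cdot z)\equiv\deg(y'_L\cdot z)\pmod 2\qquad\text{for all }z\in\mathrm{CH}_c(Y_L).$$
*In particular, this holds for $L=K$ when $c\le m-2$.*
* **(b)** *If $P$ is smooth and $2c<\dim P$, then $y$ and $y'$ have the same image in $\mathrm{CH}^c(Y_{\overline K})/2$.*

Part (b) is the basic form of Vishik's Main Tool Lemma. Vishik [V1] proved it in characteristic $0$ using algebraic cobordism. Karpenko [K2] and Fino [Fi] obtained it in odd characteristic up to the class of an element of exponent $2$. Here there is no error term and no restriction on the characteristic.

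For $L=K$ and $c=\dim Y$, part (a) recovers the inequality of [KM] for smooth complete varieties. When $\mathfrak i_1(p)=1$, it covers every $c<\dim P$. This range is optimal, as one sees by taking $Y=P$ smooth and $y$ the class of a $K$-point.

### The method

A totally isotropic subspace of $q_K$ is a family of linear spaces on $Q$, parametrized by an open subset of $P$. A line meets $P$ in two points, and we intersect the two corresponding linear spaces. This gives a cycle on $G\times Q$, where $G$ is the Grassmannian of lines. Since $G$ is cellular, the Künneth components of this cycle are defined over $F$, and so they have even degree.

We compute these degrees by restricting to the lines tangent to $P$ at its generic point. The answers are binomial coefficients. Lines contained in $P$ must be discarded, but we can arrange that they form an anisotropic quadric. Discarding them then does not affect parity.

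The use of length-two subschemes goes back to Rost's degree formula [R] and Vishik's symmetric operations [V2]. Dugger and Isaksen [DI] used the complement of a quadric as a substitute for real projective space. The relevant binomial coefficients appear in [S3, §4], where they arise from Steenrod squares.

## 2. Preliminaries

### Quadratic forms

The polar form of $\varphi$ is $b_\varphi(w,w')=\varphi(w+w')-\varphi(w)-\varphi(w')$. A form is *quasilinear* if $b_\varphi=0$. Nonzero quasilinear forms exist only in characteristic $2$. We use three standard facts.

* **(Q1)** Every closed point of an anisotropic quadric has even degree (Springer's theorem, [EKM, Corollary 18.5]). Hence the same is true of every scheme of finite type that maps to an anisotropic quadric.
* **(Q2)** If $\varphi,\psi$ are anisotropic over $L$ and $z$ is a variable, then $\varphi\perp z\psi$ is anisotropic over $L(z)$. This follows by comparing degrees in $z$.
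* **(Q3)** An anisotropic quasilinear form stays anisotropic over a separably generated extension [H2, Proposition 5.3].

**Lemma 2.1.** *After a purely transcendental extension, any form $\varphi$ has an anisotropic subspace of codimension at most $\mathfrak i_0(\varphi)$.*

*Proof.* An isotropic vector lies either in the radical of $b_\varphi$ or in a hyperbolic plane. So $\varphi$ is the orthogonal sum of an anisotropic form $\varphi'$, of $a$ hyperbolic planes, and of a zero form of dimension $b$, where $a+b\le\mathfrak i_0(\varphi)$. A hyperbolic plane represents every scalar. After adjoining variables $z_1,\dots,z_a$, the form therefore contains $\varphi'\perp\langle z_1,\dots,z_a\rangle$. This subform has codimension $a+b$ and is anisotropic by (Q2). ∎

### Localized Euler classes

Schemes are separated and of finite type over a field, and $\mathbb P(V)$ is the space of one-dimensional subspaces of $V$. Chow groups depend only on the reduced structure, so we may speak of the Chow group of a locally closed subset.

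Let $N$ be a vector bundle of rank $c$ on a pure-dimensional scheme $\Omega$, and let $f$ be a section with zero scheme $Z(f)$. The *localized Euler class* is
$$e(N,f)=0_N^![\Omega]\in\mathrm{CH}_{\dim\Omega-c}(Z(f)).$$
It commutes with flat pullback, extension of scalars, and Gysin pullback along regular embeddings. It equals $[Z(f)]$ when $f$ is a regular section. See [Fu, §14.1].

**Lemma 2.2.** *Let $0\to N_1\to N\to N_2\to0$ be an exact sequence of vector bundles, and let $f_2$ be the image of $f$ in $N_2$. The image of $e(N,f)$ in $\mathrm{CH}(Z(f_2))$ is $c_{\mathrm{top}}(N_1)\cap e(N_2,f_2)$.*

*Proof.* The zero section of $N$ factors as $\Omega\to N_1\to N$. The second map is the base change of the zero section of $N_2$ along the flat map $N\to N_2$. By [Fu, Theorems 6.2(c) and 6.5], we get $e(N,f)=0_{N_1}^!\,e(N_2,f_2)$. Here $f|_{Z(f_2)}$ is viewed as a section of $N_1$. Pushing forward to $Z(f_2)$ turns $0^!_{N_1}$ into the top Chern class of $N_1$, by [Fu, Proposition 14.1(a)] applied to each component of a representing cycle. ∎

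## 3. The secant construction

Let $V$ be the space of $p$. Since $p$ is anisotropic, it is irreducible. Thus $P$ is integral and lies in no hyperplane. The generic point of $P$ defines a point of $P(K)$, which we represent by a vector $x\in V_K$. Set
$$\varepsilon=\begin{cases}0&\text{if $p$ is quasilinear,}\\ 1&\text{otherwise.}\end{cases}$$
The subspace $x^\perp=\{w\in V_K: b_p(x,w)=0\}$ contains $x$ and has codimension $\varepsilon$. If $\varepsilon=1$, then $P$ is generically smooth, so $K/F$ is separably generated.

A *test space* is a pair $(M,A)$, where $M/K$ is a field extension and $A\subset V_M$ is a subspace such that
$$b_p(x,A)=0,\qquad x\notin A,\qquad p|_A\neq0 .$$
Let $P_A\subset\mathbb P(A)$ be the quadric of $p|_A$. Put
$$T_A=\mathbb P(A)\smallsetminus P_A,\qquad t=c_1(\mathcal O_{\mathbb P(A)}(1)).$$
For a scheme $X$ over $F$ or $K$, we write $T_A\times X$ for $T_A\times_M X_M$, and similarly with $\mathbb P(A)$ or $P_A$ in place of $T_A$. We often omit extension of scalars from the notation for cycle classes.

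**Lemma 3.1.** *Let $L/K$ be a field extension, and let $0\le d\le \dim p-\mathfrak i_0(p_L)-1-\varepsilon$. There is a test space $(M,A)$ such that $M\supset L$, $\dim A=d+1$, and $p|_A$ is anisotropic.*

*Proof.* Write $x^\perp\otimes_KL=Lx\oplus V'$, so that $\dim V'=\dim p-1-\varepsilon$. A totally isotropic subspace of $V'$ remains totally isotropic when $x$ is added to it. Hence $\mathfrak i_0(p|_{V'})\le\mathfrak i_0(p_L)-1$. By Lemma 2.1, for some extension $M/L$ the space $V'_M$ has an anisotropic subspace of dimension at least $\dim p-\mathfrak i_0(p_L)-\varepsilon$. Choose $A$ inside it. ∎

The next proposition uses the following data:

* a pure-dimensional $F$-scheme $Y$ and an open subscheme $\Omega\subset P\times Y$;
* a vector bundle $N$ of rank $c$ on $\Omega$, and a section $f$ with zero scheme $Z$;
* a closed subscheme $Y'\subset Y$ such that $Z\subset P\times Y'$ as sets.

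A subscript $x$ denotes the fibre over the generic point of $P$. Let $\overline Z$ be the closure of $Z$ in $P\times Y$. Then $\overline Z_x$ is the closure of $Z_x$ in $Y_K$.

**Proposition 3.2.** *Suppose that $f_x$ is a regular section of $N_x$. Then there are classes*
$$y_a\in\mathrm{CH}_{\dim Y-2c+a}(Y')\qquad(a\ge0),$$
*defined over $F$, with the following property. For every test space $(M,A)$, the class*
$$\sum_a t^a\times y_a\ \in\ \mathrm{CH}(T_A\times Y')$$
*is the pushforward of a class $\delta\in\mathrm{CH}(T_A\times\overline Z_x)$ of the same dimension, which satisfies*
$$\delta|_{T_A\times Z_x}=\sum_{j=0}^c t^{c-j}\times\big(c_j(N_x)\cap[Z_x]\big). \tag{3}$$

*Proof.* **Step 1: construction of the classes $y_a$.** Let $G$ be the Grassmannian of lines in $\mathbb P(V)$, with tautological rank two bundle $\mathcal S$. Let $G^\circ\subset G$ be the open set of lines not contained in $P$. Let $I\subset\mathbb P(\mathcal S|_{G^\circ})$ be the zero scheme of $p$. It has two projections
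$$\nu\colon I\to G^\circ,\qquad \pi\colon I\to P.$$
The scheme $I$ is a relative effective divisor of degree $2$ in a $\mathbb P^1$-bundle. Hence $\nu$ is finite and flat of degree $2$. We also write $\nu$ and $\pi$ for their products with $\mathrm{id}_Y$.

For a subset $\Sigma\subset P\times Y$, put
$$\Sigma^\sharp=\{w\in G^\circ\times Y:\ \pi(\nu^{-1}(w))\subset\Sigma\}.$$
The complement of $\Sigma^\sharp$ is the image under $\nu$ of the complement of $\pi^{-1}\Sigma$. The map $\nu$ is both closed and open, so $\Omega^\sharp$ is open and $\overline Z^\sharp$ is closed. Moreover,
$$Z^\sharp=\overline Z^\sharp\cap\Omega^\sharp,\qquad \overline Z^\sharp\subset G^\circ\times Y'.$$

On $\Omega^\sharp$ we have the vector bundle $N^\sharp=\nu_*\pi^*N$ of rank $2c$. The section $f$ induces a section $f^\sharp$ of $N^\sharp$, whose zero set is contained in $Z^\sharp$. Push $e(N^\sharp,f^\sharp)$ forward to $Z^\sharp$, and choose any extension of it to a class
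$$\gamma\in\mathrm{CH}_{\dim G+\dim Y-2c}(\overline Z^\sharp).$$

The restriction map $\mathrm{CH}(G\times Y')\to\mathrm{CH}(G^\circ\times Y')$ is surjective. By the Grassmann bundle theorem [Fu, §14.6], we may therefore write the image of $\gamma$ in $\mathrm{CH}(G^\circ\times Y')$ as
$$\sum_{a,b\ge0}c_1(\mathcal S^\vee)^a\,c_2(\mathcal S^\vee)^b\times y_{a,b},\qquad y_{a,b}\in\mathrm{CH}_{\dim Y-2c+a+2b}(Y'). \tag{4}$$
Set $y_a=y_{a,0}$.

**Step 2: tangent lines.** Fix a test space and write $T=T_A$. Sending $[w]$ to the line through $[x]$ and $[w]$ defines a closed embedding $\mathbb P(A)\to G_M$. For $w\in A$ we have
$$p(\lambda x+\mu w)=\mu^2p(w). \tag{5}$$
So the preimage of $G^\circ_M$ is $T$. We obtain a closed embedding $\iota\colon T\to G^\circ_M$, which is regular because both schemes are smooth over $M$. Also $\iota^*\mathcal S=\mathcal O\oplus\mathcal O(-1)$.

By (5), the pullback $I_T$ of $I$ is the first infinitesimal neighbourhood of the section $\{\mu=0\}$ in $\mathbb P(\iota^*\mathcal S)$. The conormal bundle of this section is $\mathcal O_T(1)$. Thus there is an exact sequence of $\mathcal O_{I_T}$-modules
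$$0\to\mathcal O_T(1)\to\mathcal O_{I_T}\to\mathcal O_T\to0. \tag{6}$$

On the section $\{\mu=0\}$, the map $\pi$ is the constant map $T\to\operatorname{Spec}K\to P$. It follows that, for every $\Sigma$, the preimage of $\Sigma^\sharp$ in $T\times Y$ is $T\times\Sigma_x$.

Tensor (6) with $\pi^*N$ and push forward along $\nu$, which commutes with base change. This gives an exact sequence on $T\times\Omega_x$:
$$0\to N_x\otimes\mathcal O_T(1)\to N^\sharp|_{T\times\Omega_x}\to N_x\to0 . \tag{7}$$
The section $f^\sharp$ maps to $f_x$.

**Step 3: restriction of $\gamma$.** Apply the refined Gysin map of $\iota$ and put
$$\delta=\iota^!\gamma_M\in\mathrm{CH}(T\times\overline Z_x).$$
This map commutes with proper pushforward and with restriction to open subsets [Fu, Theorem 6.2].

We have $\iota^*c_1(\mathcal S^\vee)=t$ and $\iota^*c_2(\mathcal S^\vee)=0$. So by (4), the pushforward of $\delta$ to $T\times Y'$ is $\sum_a t^a\times y_a$.

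The restriction of $\delta$ to $T\times Z_x$ is the image of the localized Euler class of $f^\sharp|_{T\times\Omega_x}$. By (7), Lemma 2.2 and the regularity of $f_x$, it equals
$$c_c\big(N_x\otimes\mathcal O_T(1)\big)\cap[T\times Z_x].$$
Expanding the top Chern class gives (3). ∎

## 4. The inequality and its consequences

### Proof of (1)

Assume $i>0$ and put $r=n-i$. By the definition of $i\circ m$, we must prove the following:
$$\binom rj\ \text{ is even whenever }\ 0\le j\le r,\quad j<i,\quad r-j<m. \tag{8}$$

Let $W$ be the space of $q$, and let $h$ be the hyperplane class of $\mathbb P(W)$. Choose a totally isotropic subspace $E\subset W_K$ of dimension $i$. Let $f_1,\dots,f_r$ be a basis of the linear forms on $W_K$ that vanish on $E$. Since $q$ vanishes on $E$, there are linear forms $g_1,\dots,g_r$ on $W_K$ such that
$$q=f_1g_1+\dots+f_rg_r. \tag{9}$$
Choose a dense open set $U\subset P$ on which all coefficients of the $f_l$ and $g_l$ are regular. Then $f=(f_1,\dots,f_r)$ is a section of $\mathcal O(1)^{r}$ on $U\times\mathbb P(W)$. By (9), its zero scheme lies in $U\times Q$.

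We now choose the data for Proposition 3.2.

*Case $\varepsilon=1$.* We first show that $g_1,\dots,g_r$ have no common zero $w\ne0$ in $E$. For $w\in E$, equation (9) gives
$$b_q(w,-)=\sum_l g_l(w)f_l.$$
So a common zero would be an isotropic vector in $R_K$, where $R$ is the radical of $b_q$. But $q|_R$ is anisotropic and quasilinear, and $K/F$ is separably generated. This contradicts (Q3). Thus $(g_1,\dots,g_r)\colon E\to K^r$ is injective. In particular $i\le r$.

Take $Y=Y'=Q$. Let $\Omega\subset U\times Q$ be the open set where the $g_l$ do not all vanish, and put
$$N=\ker\big((g_1,\dots,g_r)\colon\mathcal O(1)^r\to\mathcal O(2)\big)\quad\text{on }\Omega .$$
This is a vector bundle of rank $r-1$, and $f$ is a section of it by (9).

We have just shown that $\mathbb P(E)\subset\Omega_x$. Hence $Z_x=\mathbb P(E)$ as schemes. It has codimension $(n-2)-(i-1)=r-1$ in the Cohen–Macaulay scheme $Q_K$, so $f_x$ is regular. The total Chern class of $N_x$ is $(1+h)^r(1+2h)^{-1}$.

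*Case $\varepsilon=0$.* Take $Y=\mathbb P(W)$, $Y'=Q$, $\Omega=U\times\mathbb P(W)$ and $N=\mathcal O(1)^r$. Again $f_x$ is regular, with zero scheme $\mathbb P(E)$.

*Both cases.* We have $Y'=Q$ and
$$c=r-\varepsilon,\qquad \dim Y-c=i-1,\qquad \overline Z_x=Z_x=\mathbb P(E),\qquad c_l(N_x)\equiv\binom rl h^l\pmod 2 .$$
Proposition 3.2 gives classes $y_a\in\mathrm{CH}_{i-1-c+a}(Q)$ such that, for every test space,
$$\sum_a t^a\times y_a=\sum_{l=0}^c t^{c-l}\times\big(c_l(N_x)\cap[\mathbb P(E)]\big)\quad\text{in }\mathrm{CH}(T_A\times Q). \tag{10}$$

Let $j$ be as in (8), and put $d=c-j$. Then $d\ge0$; when $\varepsilon=1$ this uses $j<i\le r$. Also $d\le m-1-\varepsilon$. By Lemma 3.1 with $L=K$, there is a test space with $\dim\mathbb P(A)=d$ and $p|_A$ anisotropic.

By (Q1), all closed points of $P_A\times Q$ have even degree over $M$. The localization sequence therefore shows that the degree map of $\mathbb P(A)\times Q$ induces a homomorphism
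$$\deg\colon\mathrm{CH}_0(T_A\times Q)\to\mathbb Z/2 .$$

Both sides of (10) have dimension $i-1-j\ge0$. Intersect them with $h^{i-1-j}$ and take degrees. For dimension reasons, only the terms with $t^d$ contribute. We obtain
$$\deg\big(h^{i-1-j}\cap y_d\big)\equiv\binom rj\pmod2 .$$
The left side is the degree of a zero-cycle on $Q$ defined over $F$. It is even by (Q1). This proves (8), and hence (1). ∎

### Consequences

**Statements 1–4.** Taking $j=0$ in (8) gives $n-i\ge m$, which is statement 2.

Next take $q=p$, so that $r=m$ and $i=\mathfrak i_1(p)$. Since $\binom m{2^v}$ is odd, (8) forces $\mathfrak i_1(p)\le2^v$. This is statement 3.

Consequently no multiple of $2^v$ lies strictly between $m$ and $\dim p$. If $m<2^s$, then $2^s$ would be such a multiple. Hence
$$m\ge2^s. \tag{11}$$
Together with statement 2, this gives statement 1.

Finally, suppose $i>2^v$. The coefficient $\binom{m+2^v-1}{2^v}$ is odd by Lucas's theorem. So $i\circ m\ge m+2^v$, and (1) gives statement 4 for all forms.

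**Proof of Corollary B.** If $i=0$, take $a=0$. Otherwise put $a=\lfloor r/2^s\rfloor$ and $j=a2^s$. By Lucas's theorem $\binom rj$ is odd, and $r-j<2^s\le m$ by (11). So (8) forces $j\ge i$. Thus $i\le a2^s\le n-i$, which is equivalent to $|n-a2^{s+1}|\le k$. ∎

**The refinement predicted in [S6].** Suppose $i>0$ and $m>2^s$. If $[i,n-i]$ contains a multiple of $2^{s+1}$, then $n$ lies within $k$ of a positive multiple of $2^{s+2}$.

Otherwise, choose $u$ as in (2) and put $\beta=\lceil m/2^u\rceil-1$. Then $u\le s-1$, because any two consecutive multiples of $2^s$ include a multiple of $2^{s+1}$. Write the first multiple of $2^u$ in $[i,n-i]$ as $a2^{s+1}+\alpha2^u$, with $0<\alpha<2^{s+1-u}$. The interval also contains $a2^{s+1}+(\alpha+\beta)2^u$. It follows that
$$\alpha+\beta<2^{s+1-u},\qquad k\ge\beta2^u,\qquad (\alpha+\beta)2^{u+1}-k\le n-a2^{s+2}\le\alpha2^{u+1}+k .$$
These two outcomes are alternatives (i) and (iii) of [S6, Theorem 1.2(2)].

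## 5. Compositions and sharpness

**Lemma 5.1.** *Let $\sigma,\tau,\rho$ be anisotropic forms over a field $F_0$, of positive dimensions $m,i,r$. Suppose there is an $F_0(X)$-linear map $\lambda$ such that $\rho(\lambda w)=\sigma(X)\tau(w)$ for all $w$. Over $F=F_0(z)$, put*
$$p=\sigma\perp\langle-z\rangle,\qquad q=\rho\perp(-z)\tau .$$
*Then $p$ and $q$ are anisotropic, $\dim p-\mathfrak i_1(p)=m$, and $\mathfrak i_0(q_{F(P)})=i$.*

*Proof.* Anisotropy follows from (Q2). We have $K=F(P)=F_0(X)$, with $z=\sigma(X)$. This field is purely transcendental over $F_0$, so $\sigma_K$ and $\rho_K$ are anisotropic. They have codimensions $1$ and $i$ in $p_K$ and $q_K$. Hence $\mathfrak i_1(p)=1$ and $\mathfrak i_0(q_K)\le i$. The graph of $\lambda$ is a totally isotropic subspace of $q_K$ of dimension $i$. ∎

**Proof of Corollary C.** The representation theorem [EKM, Theorem 17.12] says that if an anisotropic form represents the generic value of another anisotropic form, then it contains that form. Applied over $F_0(X)$, it shows that $\sigma(X)\tau$ embeds in $\rho_{F_0(X)}$. Now apply Lemma 5.1 and (1). ∎

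To prove the converse in Theorem A, we adapt Pfister's construction for sums of squares [Pf]. We need three properties of $\circ$.

* **(H1)** If $a,b\le2^u$, then $a\circ b\le2^u$.
* **(H2)** If $2^u<a,b\le2^{u+1}$, then $a\circ b=2^{u+1}$.
* **(H3)** If $a\le2^u<b$, then $a\circ b=2^u+a\circ(b-2^u)$.

Properties (H1) and (H3) follow from $(X+Y)^{2^u}=X^{2^u}+Y^{2^u}$. For (H2), use (H1) and the fact that $X^{2^u}Y^{2^u-1}$ occurs in $(X+Y)^{2^{u+1}-1}$.

Starting from any field, adjoin variables $z_1,\dots,z_\ell$, and call the result $F_0$. Define diagonal forms $\varphi_a$ for $1\le a\le2^\ell$ by
$$\varphi_1=\langle1\rangle,\qquad \varphi_{2^u+a}=\varphi_{2^u}\perp z_{u+1}\varphi_a\quad(1\le a\le2^u).$$
Each $\varphi_a$ is an initial segment of the later ones. All are anisotropic by (Q2).

**Lemma 5.2.** *Let $a,b\le2^\ell$, let $L/F_0$ be a field extension, and let $\xi\in L^a$. There is a linear map $\lambda\colon L^b\to L^{a\circ b}$ such that*
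$$\varphi_{a\circ b}(\lambda w)=\varphi_a(\xi)\,\varphi_b(w)\qquad\text{for all }w\in L^b.$$

*Proof.* The form $\varphi_{2^u}$ is the diagonal form of a bilinear Pfister form. In every characteristic, its nonzero values are therefore similarity factors [EKM, §6]. So for each value $\theta$ of $\varphi_{2^u}$ over $L$, there is an endomorphism $\mu_\theta$ of $L^{2^u}$ with $\varphi_{2^u}(\mu_\theta w)=\theta\,\varphi_{2^u}(w)$. For $\theta=0$, take $\mu_\theta=0$.

We use induction on $a+b$. The case $a=b=1$ is clear. Otherwise choose $u$ with $2^u<\max(a,b)\le2^{u+1}$.

If both $a$ and $b$ exceed $2^u$, use (H2) and restrict the endomorphism $\mu_{\varphi_a(\xi)}$ of $L^{2^{u+1}}$ to $L^b$.

If $a\le2^u<b$, write $w=(w',w'')$ with $w'\in L^{2^u}$. Let $\lambda''$ be the map given by induction for $(a,b-2^u)$ and $\xi$. Set $\lambda w=(\mu_{\varphi_a(\xi)}w',\ \lambda''w'')$.

If $b\le2^u<a$, write $\xi=(\xi',\xi'')$ with $\xi'\in L^{2^u}$. Let $\lambda''$ be the map given by induction for $(a-2^u,b)$ and $\xi''$. Set $\lambda w=(\mu_{\varphi_{2^u}(\xi')}w,\ \lambda''w)$.

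In the last two cases, (H1) and (H3) give $\varphi_{a\circ b}=\varphi_{2^u}\perp z_{u+1}\varphi_{(a\circ b)-2^u}$, and the required identity follows. ∎

**End of the proof of Theorem A.** Let $m,n,i$ satisfy (1), and choose $\ell$ with $2^\ell\ge \max(m,n)$. Take
$$\sigma=\varphi_m,\qquad\tau=\varphi_i,\qquad\rho=\varphi_{n-i}.$$
By (1), the form $\rho$ contains $\varphi_{m\circ i}$. So Lemma 5.2, with $L=F_0(X)$ and $\xi=X$, provides the map required in Lemma 5.1. The resulting forms $p,q$ have invariants $(m,n,i)$. ∎

## 6. Rationality of cycles

Theorem D follows from an integral statement.

**Proposition 6.1.** *Let $Y$ be a smooth $F$-variety and let $y\in\mathrm{CH}^c(Y_K)$. There is a class $y'\in\mathrm{CH}^c(Y)$ with the following property. For every test space $(M,A)$ with $d=\dim\mathbb P(A)\ge c$, there is a class $\theta\in\mathrm{CH}(P_A\times Y)$ such that*
$$y'_M-y_M=\mathrm{pr}_*\big(t^{d-c}\cap\theta\big), \tag{12}$$
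*where $\mathrm{pr}$ is the projection to $Y_M$.*

*Proof.* By additivity we may assume that $y=[D]$, with $D\subset Y_K$ integral. The local ring of $Y_K$ at the generic point of $D$ is regular of dimension $c$. It is also a local ring of $P\times Y$. A regular system of parameters extends to a section $f$ of $N=\mathcal O^c$ on an open neighbourhood $\Omega\subset P\times Y$ of this point. After shrinking $\Omega$, the section $f_x$ is regular and $Z_x$ is a dense open subscheme of $D$.

Apply Proposition 3.2 with $Y'=Y$, and put $y'=y_c$. Since $N$ is trivial, (3) says that $\delta-t^c\times[D]$ vanishes on $T_A\times Z_x$. Two applications of the localization sequence now give
$$\sum_a t^a\times y_a-t^c\times[D]=\theta+\theta'\quad\text{in }\mathrm{CH}_{d-c+\dim D}(\mathbb P(A)\times Y),$$
where $\theta$ comes from $P_A\times Y$ and $\theta'$ comes from $\mathbb P(A)\times(D\smallsetminus Z_x)$.

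Intersect with $t^{d-c}$ and push forward to $Y_M$. The left side becomes $y'_M-y_M$. The contribution of $\theta'$ is a class of dimension $\dim D$ supported on $(D\smallsetminus Z_x)_M$. That set has smaller dimension, so the contribution is zero. ∎

**Proof of Theorem D.** Take $y'$ as in Proposition 6.1.

(a) By Lemma 3.1, there is a test space with $M\supset L$, $d=c$, and $p|_A$ anisotropic. Since $Y$ is smooth, $\mathrm{CH}(Y_M)$ acts on $\mathrm{CH}(P_A\times Y)$ and the projection formula holds [Fu, §8.1]. By (12), the class $(y'_M-y_M)\cdot z_M$ is the pushforward of a zero-cycle on $P_A\times Y$. Its degree is even by (Q1). Degrees do not change under the extension $M/L$, so (a) follows.

(b) Take $M=\overline K$. The vector $x$ lies in a hyperbolic plane of $V_M$. The orthogonal complement of this plane is a split nondegenerate form of dimension $\dim P\ge2c+1$. It contains a subspace $A$ on which $p$ is the orthogonal sum of $c$ hyperbolic planes and $\langle1\rangle$. This is a test space with $d=2c$.

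If $c=0$, then $P_A$ is empty and (12) gives the result. Otherwise $P_A$ is a split smooth quadric of dimension $2c-1$. It is cellular, so $\theta$ is a sum of external products $\alpha\times\beta$ of homogeneous classes [Fu, Example 1.10.2]. Such a product contributes to (12) only if $\dim\alpha=c$, and it then contributes $\deg(t^c\cap\alpha)\,\beta$. The group $\mathrm{CH}_c(P_A)$ is generated by $t^{c-1}$, which has degree $2$ [EKM, §68]. Hence $y'_M-y_M\in2\,\mathrm{CH}^c(Y_M)$. ∎
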